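\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bfa}{\mathbf{A}}
\newcommand{\bfb}{\mathbf{B}}
\newcommand{\bfu}{\mathbf{U}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hom}{Hom}
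\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\red}{red}
\renewcommand{\bold}[1]{\medskip \noindent {\bf #1 }\nopagebreak}

\begin{document}

\title{Finite quotients of solvable groups of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The finitely generated residually finite groups with the same finite quotients as a given finitely generated, residually finite solvable group of finite rank fall into finitely many commensurability classes. They may fall into infinitely many isomorphism classes, so the Grunewald--Pickel--Segal theorem on polycyclic groups extends to finite rank only up to commensurability. We give a necessary and sufficient condition for there to be finitely many isomorphism classes. It holds for $S$-arithmetic groups and in Hirsch length at most $3$, and it fails for a finitely presented metabelian group of Hirsch length $4$.
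\end{abstract}

\maketitle

\section{Introduction}

\bold{Overview.} We decide how far a finitely generated, residually finite solvable group of finite rank is determined by its finite quotients. It is always determined up to finitely many commensurability classes. Unlike a polycyclic group, it need not be determined up to finitely many isomorphism classes. We characterize the groups for which it is, and give examples of the smallest possible Hirsch length for which it is not.

\bold{Background.} Two finitely generated groups have the same finite quotients exactly when their profinite completions are isomorphic. The {\em genus} of a finitely generated residually finite group $\Gamma$ is the set of isomorphism classes of finitely generated residually finite groups $\Delta$ with $\wh\Delta\cong\wh\Gamma$.

Pickel \cite{pickel71} proved that finitely generated nilpotent groups have finite genus. Grunewald, Pickel and Segal \cite{gps} proved that only finitely many virtually polycyclic groups can share a profinite completion. Finiteness fails for general solvable groups. There are metabelian groups of infinite genus \cite{pickel74} and solvable groups of uncountable genus \cite{nikolovsegal}. These examples have infinite rank.

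A group has {\em finite rank} if there is a bound on the number of generators needed for its finitely generated subgroups. Let $\cM$ be the class of finitely generated, residually finite, virtually solvable groups of finite rank. It contains every finitely generated virtually solvable subgroup of $\GL_n(\Q)$, and in particular the virtually polycyclic groups and the finitely generated solvable $S$-arithmetic groups over $\Q$. By Mann and Segal \cite{mannsegal}, a finitely generated residually finite group whose finite quotients have bounded rank lies in $\cM$. So the genus of a group in $\cM$ consists of groups in $\cM$.

The problem we settle is whether the theorem of \cite{gps} holds in $\cM$. As far as we know, it was not previously decided. The closest recent results are the profinite rigidity of the solvable Baumslag--Solitar groups \cite{wykowski}, the study of automorphisms of groups in $\cM$ through algebraic hulls \cite{derepengitore}, and Segal's algorithm for profinite isomorphism of virtually polycyclic groups \cite{segal26}.

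\bold{Main result.} Two groups are {\em commensurable} if they have isomorphic subgroups of finite index.

\begin{theorem}\label{mainthm}
The genus of any group in $\cM$ meets only finitely many commensurability classes.
\end{theorem}

\bold{Explicit criterion for finite genus.} Let $\Gamma\in\cM$, let $N$ be its Fitting subgroup, and let $\fn$ be the rational Lie algebra of $N$. For a field $k\supseteq\Q$, replacing $N$ by $\exp(\fn\otimes k)$ turns $\Gamma$ into a group $\Gamma_k$. The $k$-linear automorphisms of $\Gamma_k$ that induce the identity on $\Gamma/N$ are the $k$-points of a linear algebraic $\Q$-group $\bfa$.

For a prime $p$, let $\fw_p\subseteq\fn\otimes\Q_p$ be the span of the vectors contracted to $0$ by some element of $\Gamma$. This is the part of $\fn\otimes\Q_p$ that finite quotients do not see. The analogous automorphisms of $\Gamma_{\Q_p}/\exp\fw_p$ form a $\Q_p$-group $\bfb_p$. Full definitions are in Section \ref{backgroundsec}. We call $\Gamma$ {\em tame} if the natural map
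\[
\bfa(\Q_p)\to\bfb_p(\Q_p)
\]
has cocompact image for every $p$.

\begin{theorem}\label{criterion}
A group in $\cM$ has finite genus if and only if every group in its genus is tame.
\end{theorem}

Tameness depends only on $\Gamma_\Q$, and the proof of Theorem \ref{mainthm} shows that a genus gives rise to finitely many such groups. Moreover $\fw_p=0$ for almost all $p$. The criterion therefore consists of finitely many conditions. In many cases it can be checked on $\Gamma$ alone.

\begin{corollary}\label{finitecor}
Let $\Gamma\in\cM$. If $\fw_p$ has a $\Gamma$-invariant complement in $\fn\otimes\Q_p$ for every $p$, then $\Gamma$ has finite genus. This applies in each of the following cases.
\begin{enumerate}
\item The Fitting subgroup of $\Gamma$ is virtually abelian.
\item $\Gamma$ has Hirsch length at most $3$.
\item $\Gamma$ is an $S$-arithmetic subgroup of a solvable $\Q$-group.
\end{enumerate}
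\end{corollary}

\begin{remark}
If $\Gamma$ is virtually polycyclic then every $\fw_p$ is zero, and Corollary \ref{finitecor} gives back the theorem of \cite{gps}. We do not use that theorem.
\end{remark}

\bold{Infinite genus.} Neither the word ``commensurability'' in Theorem \ref{mainthm} nor the number $3$ in Corollary \ref{finitecor} can be improved.

\begin{theorem}\label{examplethm}
Fix a prime $p$. For $n\geq0$ let $\Gamma_n$ be the group with generators $x,z,a,t$ and relations
\begin{gather*}
[x,z]=[a,z]=[a,t]=1,\\
axa^{-1}=xz^{p^n},\qquad txt^{-1}=(xz)^p,\qquad tzt^{-1}=z^p .
\end{gather*}
Each $\Gamma_n$ is a torsion-free metabelian subgroup of $\GL_3(\Z[1/p])$ of Hirsch length $4$, and has index $p^n$ in $\Gamma_0$. The groups $\Gamma_n$ are pairwise nonisomorphic and have isomorphic profinite completions.
\end{theorem}

\bold{Sources of the method.} Studenmund \cite{studenmund} showed that the abstract commensurator of a solvable $S$-arithmetic group is the group of rational points of an algebraic group. His argument restricts a commensuration to the unipotent part and extends it by Mal'cev rigidity. The action on the torus is controlled by rigidity of tori, and what remains is a derivation. We apply these steps to an isomorphism of profinite completions. Our group $\bfa$ plays the role of his algebraic group, and Proposition \ref{toprigid}, proved by Kummer theory, replaces rigidity of tori.

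The use of the finiteness theorems of Borel and Borel--Serre to bound a genus is due to Pickel \cite{pickel71}. The idea of controlling the action on the Fitting subgroup by congruence properties of algebraic numbers comes from the polycyclic case; see \cite{gps} and \cite{segalbook}.

\section{Background and definitions}\label{backgroundsec}

Let $\Gamma\in\cM$. Its Fitting subgroup $N$ is nilpotent, the torsion subgroup $\tau$ of $N$ is finite, and
\[
\Pi=\Gamma/N
\]
is finitely generated and virtually abelian; see \cite[Chapters 5 and 10]{lennoxrobinson}. Write $\bar\Gamma=\Gamma/\tau$.

A finite-dimensional nilpotent Lie algebra $\fu$ over a field $F$ of characteristic zero defines a group $U=\exp\fu$ by the Campbell--Hausdorff formula. For a commutative $F$-algebra $k$ put $U_k=\exp(\fu\otimes k)$. The group $N/\tau$ embeds in its Mal'cev completion $N_\Q=\exp\fn$. A subgroup of $N_\Q$ is {\em spanning} if its logarithm spans $\fn$. This is equivalent to containing $\exp\Lambda$ for some lattice $\Lambda\subset\fn$. See \cite[Chapter 6]{segalbook} for the Mal'cev correspondence.

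An {\em $F$-extension} of $\Pi$ is a group $E$ with a normal subgroup $U=\exp\fu$, such that $E$ acts $F$-linearly on $\fu$, together with an identification $E/U=\Pi$. These arise as follows. Suppose $H/M=\Pi$, the group $H$ acts on $U$, and $\iota:M\to U$ is an equivariant homomorphism such that each $x\in M$ acts as conjugation by $\iota(x)$. The {\em pushout}
\[
(U\rtimes H)\big/\{(\iota(x)^{-1},x): x\in M\}
\]
has normal subgroup $U$ with quotient $\Pi$. Pushing out along $N\to N_k$ defines $\Gamma_k$, and pushing out along $U\to U_k$ defines $E_k$. The image of $\Gamma$ in $\Gamma_\Q$ is $\bar\Gamma$. A subgroup $\Delta\leq\Gamma_\Q$ is {\em full} if it maps onto $\Pi$ and $\Delta\cap N_\Q$ is spanning.

\begin{lemma}\label{extend}
Let $F$ be $\Q$ or $\Q_p$, and let $E$ be an $F$-extension. Let $H\leq E$ satisfy $HU=E$, with $H\cap U$ spanning if $F=\Q$ and open if $F=\Q_p$. Let $H'\leq E'$ be a second such pair. Suppose an isomorphism $H\to H'$ carries $H\cap U$ onto $H'\cap U'$, continuously if $F=\Q_p$. Then it extends uniquely to an isomorphism $E\to E'$ that induces an $F$-linear isomorphism $\fu\to\fu'$.
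\end{lemma}
\begin{proof}
Every element of $U$ has a positive power in $H\cap U$, so $U$ is the Mal'cev completion of $H\cap U$. The map therefore extends uniquely to $U\to U'$ and is $\Q$-linear on Lie algebras. If $F=\Q_p$ it is continuous, hence $\Q_p$-linear. By uniqueness it is equivariant. Finally, $E$ and $E'$ are the pushouts of $H$ and $H'$.
\end{proof}

A {\em $\Pi$-isomorphism} $E_k\to E'_k$ is an isomorphism that induces the identity on $\Pi$ and a $k$-linear map on Lie algebras.

\begin{lemma}\label{variety}
For $F$-extensions $E$ and $E'$, the $\Pi$-isomorphisms $E_k\to E'_k$ are the $k$-points of an affine $F$-variety $\Isom(E,E')$. The variety $\Isom(E,E)$ is a linear algebraic group, and $\Isom(E,E')$ is empty or a torsor under it.
\end{lemma}
\begin{proof}
Take a finite presentation of $\Pi$ with relators $w_j$. Lift its generators to $g_1,\dots,g_m\in E$ and to $h_1,\dots,h_m\in E'$. A $\Pi$-isomorphism consists of a Lie algebra isomorphism $f:\fu\otimes k\to\fu'\otimes k$ and an assignment $g_i\mapsto u_ih_i$ with $u_i\in U'_k$. Such data define a homomorphism exactly when
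\[
f\circ\Ad(g_i)=\Ad(u_ih_i)\circ f,\qquad f\bigl(w_j(g_1,\dots,g_m)\bigr)=w_j(u_1h_1,\dots,u_mh_m)
\]
for all $i$ and $j$. These are polynomial equations over $F$ in $(f,u_1,\dots,u_m)$. Composition is polynomial too, and $\Isom(E,E)$ is a closed subgroup of $U^m\rtimes\Aut(\fu)$.
\end{proof}

For a prime $p$, define $\fw_p$ to be the sum over $\gamma\in\Gamma$ of the subspaces
\[
\{v\in\fn\otimes\Q_p : \Ad(\gamma)^nv\to0\text{ as }n\to\infty\}.
\]
It is the smallest invariant subspace such that all eigenvalues of $\Gamma$ on the quotient have absolute value $1$.

We record two observations. By Zariski density, a subspace of $\fn\otimes k$ invariant under a full subgroup is invariant under $\Gamma_k$ and is an ideal. Also, the eigenvalues of an element of $\Gamma_k$ on an invariant quotient depend only on its image in $\Pi$, because $N_k$ is normal and acts unipotently. It follows that $\fw_p$ is an ideal, that any full subgroup may replace $\Gamma$ in its definition, and that it is respected by $\Pi$-isomorphisms over $\Q_p$ or $\overline{\Q}_p$.

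The set $\Sigma=\{p:\fw_p\neq0\}$ is finite, since $\Ad(\Gamma)$ is a finitely generated group of rational matrices. Put
\[
W_p=\exp\fw_p,\qquad U_p=N_{\Q_p}/W_p,\qquad \Gamma^{(p)}=\Gamma_{\Q_p}/W_p ,
\]
and define
\[
\bfa=\Isom(\Gamma_\Q,\Gamma_\Q),\qquad \bfb_p=\Isom(\Gamma^{(p)},\Gamma^{(p)}).
\]
A subgroup $H\leq\bfb_p(\Q_p)$ is {\em cocompact} if $HC=\bfb_p(\Q_p)$ for some compact set $C$.

We will use three results from number theory. Let $\A$ be the ring of finite adeles of $\Q$.

\begin{theorem}[{\cite[Thm 7.1]{borelserre}}]\label{bs}
Let $\bfa$ be a linear algebraic $\Q$-group and $\Sigma$ a finite set of primes. Up to isomorphism, only finitely many $\bfa$-torsors over $\Q$ have a $\Q_p$-point for every prime $p\notin\Sigma$.
\end{theorem}

\begin{theorem}[{\cite[Thm 5.1]{borel}}]\label{borel}
If $\bfa$ is a linear algebraic $\Q$-group and $C\leq\bfa(\A)$ is an open subgroup, then $\bfa(\Q)\backslash\bfa(\A)/C$ is finite.
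\end{theorem}

\begin{theorem}[{\cite{ribet}, \cite[Thm 3.1]{peruccasgobba}}]\label{kummer}
Let $K$ be a number field and $R\leq K^*$ a free abelian group of finite rank. There is a constant $c$ such that, for all $n$, the Galois group of $K(\mu_n,R^{1/n})$ over $K(\mu_n)$ has index at most $c$ in $\Hom(R/R^n,\mu_n)$.
\end{theorem}

\section{Proof of main theorems}\label{proofsec}

We first describe the finitely generated full subgroups of $\Gamma_\Q$ and their profinite completions. The group $\Gamma_\A$ is locally compact, with $N_\A$ as an open subgroup and $\Gamma_\Q$ as a dense subgroup. Put
\[
W=\prod_{p\in\Sigma}W_p,\qquad G=\Gamma_\A/W,\qquad U=N_\A/W .
\]
Then $\Gamma_\Q$ embeds in $G$, and $U$ is the restricted product of the groups $U_p$. The group $U$ is a directed union of compact open subgroups. Each of these is the product of its Sylow subgroups, which are its intersections with the $U_p$.

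Let $\cD$ be the set of open subgroups $D\leq G$ such that $DU=G$ and $D\cap U$ is compact. Write $D[p]$ for the image of $D$ under the natural map $G\to\Gamma^{(p)}$, and $\wh D$ for the completion of $D$ with respect to its open subgroups of finite index.

\begin{lemma}\label{adelic}
\begin{enumerate}
\item Taking closures in $G$ gives a bijection from the finitely generated full subgroups of $\Gamma_\Q$ onto $\cD$. Any two such subgroups are commensurable.
\item If $\Delta$ corresponds to $D$, then $\wh\Delta=\wh D$. The sequence
\[1\to D\cap U\to\wh D\to\wh\Pi\to1\]
is exact, and $D$ is the preimage of $\Pi$ in $\wh D$.
\item A member $D$ of $\cD$ is determined by the groups $D[p]$. Any two members have the same image in $\Gamma^{(p)}$ for almost all $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A subgroup of $\Gamma_\Q$ is open in the topology induced from $\Gamma_\A$ exactly when its intersection with $N_\Q$ is spanning. By density, taking closures is an index-preserving bijection from these subgroups to the open subgroups of $\Gamma_\A$.

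Let $\Delta$ be full. If $\delta\in\Delta$ contracts $v\in\fn\otimes\Q_p$, then $\delta^n\exp(v)\delta^{-n}\to1$. So $\exp v$ lies in the closure of $\Delta$, which is open. These elements generate $W_p$, so the closure contains $W$. Thus full subgroups correspond to open subgroups $D\leq G$ with $DU=G$.

Suppose $\Delta$ is also finitely generated, and let $M=\Delta\cap N_\Q$. As $\Pi$ is finitely presented, $M$ is the normal closure in $\Delta$ of a finite set. As $\Pi$ is virtually abelian, there are $\delta_1,\dots,\delta_s\in\Delta$ such that the products $\delta_1^{n_1}\cdots\delta_s^{n_s}$ cover $\Pi$. The conjugates of the finite set by these products generate $M$ modulo $[M,M]$. They therefore generate $M$, which is nilpotent.

Each $\Ad(\delta_i)$ generates a bounded group of automorphisms of the Lie algebra of $U_p$, since its eigenvalues there are units. Given a lattice $\Lambda\subset\fn$, it preserves $\Lambda\otimes\Z_p$ for almost all $p$. So our generating set for $M$ is relatively compact in $U$. Hence $D\cap U$, the closure of $M$, is compact.

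An inclusion between members of $\cD$ has finite index. If a full subgroup $\Delta$ has closure in $\cD$, then any finitely generated full subgroup of $\Delta$ has finite index in it, so $\Delta$ is finitely generated. Two finitely generated full subgroups have finite index in the group they generate.

(2) Finite-index subgroups of $\Delta$ correspond to finite-index open subgroups of its closure in $\Gamma_\A$. These contain $W$, because $W$ is radicable. So $\wh\Delta=\wh D$. The closed subgroups generated by the $m$th powers in $D\cap U$ are open and normal in $D$, and they form a neighbourhood basis of $1$. The quotient of $D$ by each is finitely generated and finite-by-(virtually abelian), hence residually finite. Thus $D\cap U$ embeds in $\wh D$, and the remaining assertions follow.

(3) Suppose the image of $g\in G$ lies in $D[p]$ for every $p$. Choose $d\in D$ with $d^{-1}g\in U$. The components of $d^{-1}g$ lie in $D[p]\cap U_p=D\cap U_p$, so $g\in D$. Next, if $D\leq D'$ in $\cD$, then $D\cap U_p=D'\cap U_p$ for almost all $p$, and $D[p]=D'[p]$ for these $p$. By (1), any two members of $\cD$ lie in a third.
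\end{proof}

From now on $D$ denotes the closure of $\bar\Gamma$, and $L_p=D\cap U_p$. Let $\overline N$ be the closure of $N$ in $\wh\Gamma$. Lemma \ref{adelic} gives
\begin{equation}\label{closure}
\wh\Gamma/\tau=\wh D,\qquad \overline N/\tau=\prod_pL_p,\qquad \wh\Gamma/\overline N=\wh\Pi .
\end{equation}
In particular $\tau$ is the torsion subgroup of $\overline N$. By Lemma \ref{extend}, the group $U_p$ is determined by $L_p$, and conjugation defines a continuous representation of $\wh\Pi$ on the abelianization $V_p$ of $U_p$. This representation depends only on the pair $(\wh\Gamma,\overline N)$.

Put $V=\fn/[\fn,\fn]$, so that $V_p=V\otimes\Q_p$ for $p\notin\Sigma$. Let $\Pi_0\leq\Pi$ be a free abelian normal subgroup of finite index. Its action on $V$ is triangular over some number field $K$, with diagonal characters $\chi_1,\dots,\chi_d:\Pi_0\to K^*$.

\begin{lemma}\label{faithful}
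The homomorphism $\chi=(\chi_1,\dots,\chi_d)$ is injective.
\end{lemma}
\begin{proof}
Let $H\leq\Gamma$ be the preimage of $\ker\chi$, a normal subgroup of $\Gamma$. It acts unipotently on $V$, hence on $\fn$, and $H/N$ is abelian. So $H/\tau$ is nilpotent. The centralizer of $\tau$ in $H$ is then nilpotent and normal in $\Gamma$, so it lies in $N$. It has finite index in $H$. Hence $\ker\chi$ is finite, and therefore trivial.
\end{proof}

Let $R\leq K^*$ be finitely generated. For almost all primes $\fp$ of $K$, reduction modulo $\fp$ is defined on $R$ and extends continuously to a homomorphism $\red_\fp$ on $\wh R$.

\begin{lemma}\label{support}
Let $E_1,\dots,E_m$ be subgroups of $\wh R$. Suppose that for almost every $\fp$ some $E_i$ lies in $\ker\red_\fp$. Then some $E_i$ lies in the torsion subgroup of $R$.
\end{lemma}
\begin{proof}
The groups $R$ and $\wh R$ have the same torsion subgroup. Suppose each $E_i$ contains an element $b_i$ of infinite order. Replacing $R$ and the $b_i$ by powers, we may assume $R$ is torsion-free. Let $c$ be as in Theorem \ref{kummer}. Choose $n$ so that each $b_i$ has order greater than $mc$ in $\wh R/\wh R^{\,n}=R/R^n$.

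The characters in $\Hom(R/R^n,\mu_n)$ that kill $b_i$ form a subgroup of index greater than $mc$. These $m$ subgroups cannot cover a subgroup of index at most $c$. So some element $\sigma$ of the Galois group in Theorem \ref{kummer} defines a character that kills no $b_i$. By the Chebotarev density theorem, infinitely many primes $\fp$ of $K$ have $\sigma$ as a Frobenius element. If such a prime has norm $q$, then $n$ divides $q-1$, and the character of $\sigma$ reduces to $b\mapsto\red_\fp(b)^{(q-1)/n}$. Hence $\red_\fp(b_i)\neq1$ for all $i$, a contradiction.
\end{proof}

\begin{lemma}\label{fitting}
Every nilpotent normal subgroup of $\wh\Gamma$ lies in $\overline N$.
\end{lemma}
\begin{proof}
Let $X$ be such a subgroup. We may assume it is closed and contains $\overline N$. Put $Y=X/\overline N\leq\wh\Pi$. Since $X$ is nilpotent, $Y$ acts unipotently on each $V_p$.

Let $R$ be generated by the values of the $\chi_i$, and extend $\chi$ continuously to $\wh\Pi_0\to\wh R^{\,d}$. The extension is injective, because completion is exact on finitely generated abelian groups. For $y\in Y\cap\wh\Pi_0$ we have $\red_\fp\chi_i(y)=1$ for all $i$ and almost all $\fp$. By Lemma \ref{support}, $\chi(y)$ has finite order, so $y=1$. Therefore $Y$ is finite and centralizes $\wh\Pi_0$.

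The centralizer of $\wh\Pi_0$ in $\wh\Pi$ is $\wh C$, where $C$ is the centralizer of $\Pi_0$ in $\Pi$. The group $C$ is center-by-finite, so it has a finite normal subgroup $T$ with $C/T$ free abelian. Then $\wh C/T$ is torsion-free, so $Y\leq T\leq\Pi$. It follows that $X=\overline N(X\cap\Gamma)$. Finally, $X\cap\Gamma$ is nilpotent and normal in $\Gamma$, so it lies in $N$.
\end{proof}

Now let $\Delta$ belong to the genus of $\Gamma$, and identify $\wh\Delta$ with $\wh\Gamma$. Applying Lemma \ref{fitting} to both groups shows that $\Fitt(\Delta)$ has closure $\overline N$. So its torsion subgroup is $\tau$, and $\Pi'=\Delta/\Fitt(\Delta)$ is a subgroup of $\wh\Pi$ with completion $\wh\Pi$.

\begin{proposition}\label{toprigid}
After conjugating $\Delta$ in $\wh\Gamma$, we have $\Pi'=\Pi$.
\end{proposition}
\begin{proof}
Put $\Pi_0'=\Pi'\cap\wh\Pi_0$, a free abelian group with completion $\wh\Pi_0$. Let $\chi'=(\chi'_j)$ be its list of characters, defined using $\Delta$. Choose $K$ and $R$ so that all $\chi_i$ and $\chi'_j$ take values in $R$. Extend them continuously to maps $\wh\Pi_0\to\wh R$.

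Let $\fp$ be a prime of $K$ above $p$. For almost all $\fp$, each of the two lists describes the composition factors of the $\wh\Pi_0$-module $V_p\otimes K_\fp$. So for each $j$ and almost every $\fp$ there is an $i$ with $\red_\fp\circ\chi'_j=\red_\fp\circ\chi_i$. Fix $j$ and apply Lemma \ref{support} to the images of the homomorphisms $\chi'_j\chi_i^{-1}$. We obtain a single $i$ with
\[
(\chi'_j)^w=\chi_i^w\quad\text{on }\wh\Pi_0,
\]
where $w$ is the order of the torsion subgroup of $R$.

For $y\in\Pi_0$, it follows that $\chi'(y^w)\in R^d$. The map $\chi'$ is injective on $\wh\Pi_0$ by Lemma \ref{faithful}, and $R^d/\chi'(\Pi_0')$ embeds in its profinite completion. Hence $y^w\in\Pi'_0$. Since $\wh\Z/\Z$ is torsion-free, $y\in\Pi_0'$. By symmetry $\Pi_0'=\Pi_0$.

The finite groups $\Pi/\Pi_0$ and $\Pi'/\Pi_0$ are now both complements to $\wh\Pi_0/\Pi_0$ in $\wh\Pi/\Pi_0$. They differ by a derivation with values in $\wh\Pi_0/\Pi_0$, which is a $\Q$-vector space. Every such derivation of a finite group is inner, so the two complements are conjugate.
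\end{proof}

We realize each member of the genus as a subgroup $\Delta\leq\wh\Gamma$ with image $\Pi$ in $\wh\Pi$. This makes $\Delta_\Q$ a $\Q$-extension of $\Pi$. Write $D_\Delta$ for the analogue of $D$.

\begin{proposition}\label{local}
For every prime $p$ there is a $\Pi$-isomorphism $\theta_p:\Gamma^{(p)}\to\Delta^{(p)}$ carrying $D[p]$ onto $D_\Delta[p]$. The set $\Sigma$ is the same for $\Delta$ as for $\Gamma$.
\end{proposition}
\begin{proof}
By Lemma \ref{adelic}(2), both $D$ and $D_\Delta$ are the preimage of $\Pi$ in $\wh\Gamma/\tau$. Dividing by $\prod_{\ell\neq p}L_\ell$ identifies $D[p]$ with $D_\Delta[p]$. Lemma \ref{extend} extends this identification to $\theta_p$. The set $\Sigma$ consists of the primes at which $\dim U_p$ is less than its maximum value, so it agrees for the two groups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Proposition \ref{local}, the variety $X_\Delta=\Isom(\Gamma_\Q,\Delta_\Q)$ has a $\Q_p$-point for every $p\notin\Sigma$. It is thus an $\bfa$-torsor, and by Theorem \ref{bs} only finitely many torsors occur as $\Delta$ ranges over the genus.

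Suppose $\psi:X_{\Delta}\to X_{\Delta'}$ is an isomorphism of torsors over $\Q$. The element $\psi(\phi)\circ\phi^{-1}$ does not depend on $\phi\in X_\Delta(\overline\Q)$, so it is Galois-invariant. It is therefore a $\Pi$-isomorphism $\Delta_\Q\to\Delta'_\Q$. By Lemma \ref{adelic}(1), the groups $\Delta/\tau$ and $\Delta'/\tau$ are commensurable. Since $\Delta$ and $\Delta'$ are residually finite, each has a finite-index subgroup meeting $\tau$ trivially. So they are commensurable as well.
\end{proof}

It remains to count the groups that give the same torsor. Let $\A^\Sigma$ denote the adeles away from $\Sigma$, and put
\[
\cB=\bfa(\A^\Sigma)\times\prod_{p\in\Sigma}\bfb_p(\Q_p).
\]
This group acts on $G$ and permutes $\cD$, and there is a natural map $\bfa(\A)\to\cB$. In the coordinates of Lemma \ref{variety}, with the $g_i$ taken in $\bar\Gamma$, the stabilizer $\cK$ of $D$ is given by the conditions $f(D\cap U)=D\cap U$ and $u_i\in D\cap U$. So $\cK$ is compact and open.

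\begin{lemma}\label{doublecosets}
The set $\bfa(\Q)\backslash\cB/\cK$ is finite if and only if $\Gamma$ is tame.
\end{lemma}
\begin{proof}
If the set is finite, projecting to $\bfb_p(\Q_p)$ shows that the image of $\bfa(\Q_p)$ is cocompact for $p\in\Sigma$. For other $p$ the two groups coincide. Conversely, if $\Gamma$ is tame then $\bfa(\A)$ has finitely many orbits on $\cB/\cK$, with open stabilizers. By Theorem \ref{borel}, each is a finite union of $\bfa(\Q)$-orbits.
\end{proof}

\begin{lemma}\label{outer}
Let $\mathcal E$ be the group of automorphisms of $\Gamma_\Q$ that preserve $N_\Q$. Each $\mathcal E$-orbit of full subgroups is a finite union of $\bfa(\Q)$-orbits.
\end{lemma}
\begin{proof}
Choose $\Pi_0$ characteristic in $\Pi$. The group $\mathcal E$ acts linearly on $V$, so it permutes the characters $\chi_i$. By Lemma \ref{faithful}, a finite-index subgroup of $\mathcal E$ acts trivially on $\Pi_0$ and on $\Pi/\Pi_0$. Its elements act on $\Pi$ through derivations $\Pi/\Pi_0\to\Pi_0$, and $H^1(\Pi/\Pi_0,\Pi_0)$ is finite. So the subgroup $\mathcal E_0$ that induces inner automorphisms of $\Pi$ has finite index in $\mathcal E$.

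If $\Delta$ is full, each element of $\mathcal E_0$ is conjugation by an element of $\Delta$ followed by an element of $\bfa(\Q)$. Thus $\mathcal E_0$ and $\bfa(\Q)$ have the same orbits on full subgroups.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose every group in the genus is tame. The proof of Theorem \ref{mainthm} divides the genus into finitely many classes, within each of which the extensions $\Delta_\Q$ are $\Pi$-isomorphic. We show that each class is finite. Replacing $\Gamma$ by a member of the class, we may assume that $\Gamma$ belongs to it.

For $\Delta$ in the class, fix a $\Pi$-isomorphism $\Delta_\Q\to\Gamma_\Q$. Then $\bar\Delta=\Delta/\tau$ becomes a finitely generated full subgroup of $\Gamma_\Q$, with closure $D_\Delta\in\cD$. Proposition \ref{local} gives elements $\theta_p\in\bfb_p(\Q_p)$ carrying $D[p]$ to $D_\Delta[p]$. By Lemma \ref{adelic}(3), we may take $\theta_p=1$ for almost all $p$, and the resulting $\theta\in\cB$ satisfies $\theta(D)=D_\Delta$. Lemmas \ref{doublecosets} and \ref{adelic}(1) now leave finitely many possibilities for $\bar\Delta$ up to isomorphism.

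Choose an open normal subgroup $\Omega\leq\wh\Gamma$ meeting $\tau$ trivially. Then $\Delta$ embeds in $\bar\Delta\times\wh\Gamma/\Omega$ with index at most $[\wh\Gamma:\Omega]$. A finitely generated group has finitely many subgroups of each finite index, so there are finitely many possibilities for $\Delta$.

Conversely, suppose some group in the genus is not tame. We may assume it is $\Gamma$. For $\theta\in\cB$, let $\bar\Delta_\theta\leq\Gamma_\Q$ be the finitely generated full subgroup with closure $\theta(D)$. By Lemma \ref{adelic}(2), the map $\theta^{-1}$ embeds $\bar\Delta_\theta$ in $\wh D=\wh\Gamma/\tau$ and identifies its profinite completion with this group. Let $\Delta_\theta$ be its preimage in $\wh\Gamma$. This group is finitely generated and residually finite. The map $\wh\Delta_\theta\to\wh\Gamma$ is an isomorphism on $\tau$ and modulo $\tau$, so $\Delta_\theta$ lies in the genus of $\Gamma$.

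By Lemma \ref{fitting}, $\Fitt(\Delta_\theta)=\Delta_\theta\cap\overline N$. Its torsion subgroup is $\tau$, and its quotient by $\tau$ is $\bar\Delta_\theta\cap N_\Q$. So an isomorphism $\Delta_\theta\to\Delta_{\theta'}$ induces, by Lemma \ref{extend}, an element of $\mathcal E$ carrying $\bar\Delta_\theta$ to $\bar\Delta_{\theta'}$. By Lemma \ref{outer}, each isomorphism class accounts for only finitely many double cosets in $\bfa(\Q)\backslash\cB/\cK$. There are infinitely many double cosets by Lemma \ref{doublecosets}, so the genus is infinite.
\end{proof}

\section{Groups of finite genus}

\begin{proof}[Proof of Corollary \ref{finitecor}]
Suppose $\fw_p$ has an invariant complement $\mathfrak c$. Then $\mathfrak c$ is an ideal, so $N_{\Q_p}=W_p\times\exp\mathfrak c$. Hence $\Gamma_{\Q_p}$ is the fibre product over $\Pi$ of $\Gamma^{(p)}$ and $\Gamma_{\Q_p}/\exp\mathfrak c$. Any element of $\bfb_p(\Q_p)$ lifts to $\bfa(\Q_p)$ by acting trivially on the second factor. So $\Gamma$ is tame.

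Let $\Delta$ be any group in the genus. The variety $X_\Delta$ is nonempty, so there is a $\Pi$-isomorphism $\Gamma_{\overline\Q_p}\to\Delta_{\overline\Q_p}$. It shows that the ideal $\fw_p$ of $\Delta$ admits a $\Delta$-equivariant projection over $\overline\Q_p$. The existence of such a projection is a system of linear equations over $\Q_p$, so there is one over $\Q_p$. Thus $\Delta$ is tame too, and Theorem \ref{criterion} applies.

We now check the hypothesis in the three cases.

(1) Here $\fn$ is abelian, so $\Pi$ acts on it. Decompose $\fn\otimes\overline\Q_p$ into joint generalized eigenspaces for $\Pi_0$. Those whose characters take only unit values sum to a $\Pi$-invariant subspace defined over $\Q_p$. The others sum to $\fw_p\otimes\overline\Q_p$.

(2) Either $\dim\fn\leq2$, so that $\fn$ is abelian, or $\Pi$ is finite, so that every $\fw_p$ vanishes.

(3) Let $\bfu$ be the unipotent radical of the ambient $\Q$-group. As in \cite[\S3]{studenmund}, $\Gamma$ has a finite-index subgroup $\Gamma'=P\rtimes T$. Here $P$ is an $S$-arithmetic subgroup of $\bfu$, every element of $P$ has a $p$th root in $P$ for $p\in S$, and $T$ is a free abelian subgroup of a torus. Let $T_0\leq T$ be the centralizer of $\bfu$. Since $T$ acts semisimply, $\Fitt(\Gamma')=P\times T_0$. This group is commensurable with $N$, so
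\[
\fn=\operatorname{Lie}(\bfu)\oplus(T_0\otimes\Q),
\]
with $\Gamma'$ preserving the first summand and fixing the second.

If $p\notin S$, all eigenvalues are $p$-adic units and $\fw_p=0$. If $p\in S$, the image of $P$ in $U_p$ lies in a pro-$p$ group, so it is trivial. Hence $\fw_p=\operatorname{Lie}(\bfu)\otimes\Q_p$, and there is a $\Gamma'$-equivariant projection onto it. Averaging over $\Gamma/\Gamma'$ makes the projection $\Gamma$-equivariant.
\end{proof}

\section{Groups of infinite genus}

This section does not depend on the previous ones, apart from the final remark. Let
\[
M=\Z[1/p][\epsilon]/(\epsilon^2),
\]
so that $M\cong\Z[1/p]^2$ additively. Let $Q_n$ be the group of units of $M$ generated by $a=1+p^n\epsilon$ and $t=p(1+\epsilon)$. Then
\begin{equation}\label{action}
a^it^j=p^j\bigl(1+(p^ni+j)\epsilon\bigr),
\end{equation}
so $Q_n\cong\Z^2$.

\begin{proof}[Proof of Theorem \ref{examplethm}]
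The nilpotent subgroup $\Z[\epsilon]\rtimes\langle a\rangle$ of $M\rtimes Q_n$ is conjugated into itself by $t$, and $M$ is the union of the groups $t^{-k}\Z[\epsilon]$. So $M\rtimes Q_n$ is an ascending HNN extension of this subgroup. Taking $x=1\in M$ and $z=\epsilon$ gives the presentation in the theorem. Thus
\[
\Gamma_n=M\rtimes Q_n .
\]
This group is torsion-free and metabelian of Hirsch length $4$. Its affine action on $M$ embeds it in $\GL_3(\Z[1/p])$. By (\ref{action}), it has index $p^n$ in $\Gamma_0$.

Every finite-index subgroup of $M$ contains $kM$ for some $k$ prime to $p$. Hence
\[
\wh\Gamma_n=\wh M\rtimes\wh\Z^2,\qquad \wh M=\prod_{\ell\neq p}\Z_\ell[\epsilon],
\]
where $(i,j)\in\wh\Z^2$ acts by the formula (\ref{action}). Let $\nu\in\wh\Z^*$ have component $1$ at $p$ and component $p^n$ at every other prime. Then $\nu$ and $p^n$ act in the same way on $\wh M$. So $(v,i,j)\mapsto(v,\nu i,j)$ is an isomorphism $\wh\Gamma_n\to\wh\Gamma_0$.

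Finally, suppose $\Gamma_n\cong\Gamma_m$ with $n<m$. In both groups, $M$ is the set of elements having a $p^k$th root for every $k$. The isomorphism therefore restricts to some $g\in\GL_2(\Z[1/p])$ with $gQ_ng^{-1}=Q_m$, where elements of $M$ are viewed as multiplication operators. The unipotent elements of $Q_n$ form the cyclic group generated by $1+p^n\epsilon$, and likewise for $Q_m$. So $g\epsilon g^{-1}=\pm p^{m-n}\epsilon$, and
\[
gtg^{-1}=p(1\pm p^{m-n}\epsilon).
\]
By (\ref{action}), this lies in $Q_m$ only if $\pm p^{m-n}=p^mi+1$ for some integer $i$. That is impossible modulo $p$.
\end{proof}

\begin{remark}
The failure of tameness is easy to see here. For $\Gamma=\Gamma_0$ we have $N=M\rtimes\langle a\rangle$ and $\fw_p=M\otimes\Q_p$. So $\Gamma^{(p)}=a^{\Q_p}\times\langle t\rangle$, and $\bfb_p(\Q_p)$ is the affine group of maps
\[
a\mapsto a^\lambda,\qquad t\mapsto a^\mu t\qquad(\lambda\in\Q_p^*,\ \mu\in\Q_p).
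\]
An element of $\bfa(\Q_p)$ must also respect the action on $\fw_p$, which forces $\mu=\lambda-1$. The image of $\bfa(\Q_p)$ thus lies in a one-dimensional torus, and this torus is not cocompact.
\end{remark}

\end{document}
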